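\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\val}{val}

\title[Random hypersurfaces over a fixed finite field]
{Random Hypersurfaces over a Fixed Finite Field: Cartier Modules and
$p$-adic Zeros of Zeta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
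Fix an odd prime $p$, and let $X$ be a random smooth hypersurface in
$\mathbb P^{n-1}$ over $\F_p$ of degree $d>n$, where $d/n\to1$. We prove that,
as $n\to\infty$, the Frobenius eigenvalues of $X$ which are $p$-adic units have
the limiting correlation functions of a Haar random matrix over $\Z_p$. The
underlying result is a Cohen--Lenstra law for the Cartier module of the
Artin--Mazur formal group of $X$. It gives the limiting distributions of the
corank of the Hasse--Witt matrix, the number of missing unit roots, and the
excess height.

The proof combines an exponential sum estimate for higher Hasse--Witt matrices
with a count of graded modules. For Calabi--Yau hypersurfaces, the same estimate
shows that the height equals $h$ with limiting probability $(p-1)p^{-h}$, and
that the unit root becomes Haar distributed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two sets of heuristics describe Frobenius by random $p$-adic linear algebra.
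Cais--Ellenberg--Zureick-Brown \cite{CEZB} introduced random Dieudonn\'e modules,
and asked how far they govern random curves and abelian varieties over a fixed
finite field. Ellenberg--Jain--Venkatesh \cite{EJV} modeled the zeros of $p$-adic
$L$-functions by eigenvalues of Haar random matrices; see \cite{SV,KSV} for
refinements. A basic problem is to prove laws of this kind for a complete family
of varieties while the ground field stays fixed. We solve this problem for smooth
hypersurfaces of large dimension whose degree is slightly larger than the
dimension.

\subsection{The random matrix law for hypersurfaces}

If the ground field may grow, the distribution of Frobenius in a family is
controlled by monodromy. Over a fixed field this tool is not available. For
example, the generic hypersurface has invertible Hasse--Witt matrix
\cite{Ko,AS}, but this gives no information on the proportion of
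$\F_p$-points of the family with that property.

Throughout the paper, $p$ is a fixed odd prime and
\[
d=n+k,\qquad k=k(n)\geq0,\qquad k/n\longrightarrow0 .
\]
All limits are taken as $n\to\infty$. Let $X_n\subset\mathbb P^{n-1}$ be uniformly
random among smooth hypersurfaces of degree $d$ over $\F_p$. Its geometric genus is
\[
N=\dim H^{n-2}(X_n,\cO)=\binom{n+k-1}{k}.
\]
For a smooth hypersurface $X$, let $P_X\in\Z[x]$ be the characteristic polynomial
of Frobenius on $H^{n-2}_{\text{\'et}}(X_{\overline\F_p},\Q_\ell)$.

For a finite extension $K/\Q_p$, let $\cO_K^{\times,\mathrm{new}}$ be the set of
units which generate $K$ over $\Q_p$. Given
$U\subseteq\prod_{i=1}^m\cO_{K_i}^{\times,\mathrm{new}}$, let $\mathcal N_U(P)$ be the
number of tuples in $U$ whose coordinates are pairwise non-conjugate roots of $P$.
Let $\rho^{(\infty)}_{K_1,\ldots,K_m}$ be the limiting eigenvalue correlation
function of additive Haar matrices over $\Z_p$, constructed by Shen--Van Peski
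\cite[Theorem 6.2]{SV}.

\begin{thm}[Correlations of unit roots]\label{thm:roots}
Suppose $k\geq1$. Let $K_1,\ldots,K_m$ be finite extensions of $\Q_p$, and let
$U\subseteq\prod_i\cO_{K_i}^{\times,\mathrm{new}}$ be clopen. Then
\[
\lim_{n\to\infty}\E\bigl[\mathcal N_U(P_{X_n})\bigr]
=\int_U\rho^{(\infty)}_{K_1,\ldots,K_m}(x_1,\ldots,x_m)\,dx_1\cdots dx_m ,
\]
where each $\cO_{K_i}$ has Haar measure one. Moreover, $\mathcal N_U(P_{X_n})$ has
the same limiting distribution as the corresponding count for Haar matrices.
\end{thm}

For instance, $\rho^{(\infty)}_{\Q_p}=1$ by \cite[Theorem 9.1]{SV}. Hence the
expected number of Frobenius eigenvalues in $\Z_p^\times$ tends to $1-1/p$.

Theorem \ref{thm:roots} comes from an integral statement which also sees the
slopes between $0$ and $1$. The Witt vector cohomology
$M(X)=H^{n-2}(X,W\cO_X)$ is the Cartier module of the Artin--Mazur formal group
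$\Phi_X$. It is a module over the commutative ring
\[
R=\varprojlim_j\ \Z[F,V]/(FV-p,\,V^j).
\]
For a finite commutative ring $\Lambda$, let $\mu_\Lambda$ be the limiting law of
the cokernel of a large uniformly random square matrix over $\Lambda$ (see
Proposition \ref{prop:moments}).

\begin{thm}[Distribution of the Cartier module]\label{thm:cartier}
Suppose $k\geq1$. For every finite quotient ring $\Lambda$ of $R$ and every finite
$\Lambda$-module $G$,
\[
\lim_{n\to\infty}\Prob\bigl(M(X_n)\otimes_R\Lambda\cong G\bigr)=\mu_\Lambda(G).
\]
\end{thm}

No pairing appears here, in contrast with \cite{CEZB}, because Poincar\'e duality
pairs the slopes below $1$ with those above $n-3$. The following consequences are
explicit.

\begin{cor}\label{cor:explicit}
Suppose $k\geq1$, and put $\eta_c=\prod_{i>c}(1-p^{-i})$ for $c\geq0$.
\begin{enumerate}
\item The Hasse--Witt matrix of $X_n$ has corank $c$ with limiting probability
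$p^{-c^2}\eta_c^2/\eta_0$. In particular, it is invertible with limiting
probability $\eta_0$.
\item Exactly $N-c$ roots of $P_{X_n}$ are $p$-adic units with limiting probability
$p^{-c}\eta_c$.
\item The group $\Phi_{X_n}$ has height $N+c$ with limiting probability
$p^{-c}\eta_c$. In particular, it is $p$-divisible with probability tending to $1$.
\item The cokernel of $F-1$ on $M(X_n)$ is isomorphic to a given finite abelian
$p$-group $G$ with limiting probability $\eta_0/\#\Aut G$.
\end{enumerate}
\end{cor}

The closest earlier results concern curves. Garton--Thunder--Weir \cite{GTW}
determined the distribution of $a$-numbers of hyperelliptic curves in
characteristic three. Sankar \cite{San} studied the proportion of ordinary curves
in Artin--Schreier and superelliptic families. These results concern invariants
modulo $p$. On the $\ell$-adic side, the model of Friedman--Washington \cite{FW}
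is supported by Ellenberg--Venkatesh--Westerland \cite{EVW}, who let the field
grow after the genus, and by Landesman--Levy \cite{LL}, who compute each moment
over fields which are large in terms of that moment. We know of no earlier family
of varieties over a fixed finite field for which the $p$-adic eigenvalue
correlations have been determined.

\subsection{Idea of the proof}

We use surjection moments, as developed by Wood \cite{Wo}. By a theorem of
Stienstra \cite{St}, the module $M(X)$ has $N$ generators and $N$ relations, built
from coefficients of the powers $f^{p^s-1}$ of the defining form $f$. There are
two obstacles to treating these relations as random.

First, they are polynomials of high degree in the coefficients of $f$, read
modulo powers of $p$. Legendre's formula shows that a term which survives modulo
$p^\sigma$ involves at most $D=(p-1)(2\sigma-1)$ different coefficients. Using a
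binary code, we select exponentially many disjoint $D$-tuples of coefficients on
which the terms with $D$ variables form a diagonal sum. This gives doubly
exponential cancellation in the relevant character sums.

Second, the Hasse--Witt matrix is far from uniform once $k\geq p$. Its $(u,v)$
entry depends only on the vector $pv-u$, and it vanishes when that vector has a
negative coordinate. Forced zeros alone can destroy the Cohen--Lenstra law; see
\cite{KLY}. We show that the surjections affected by this structure correspond to
graded modules over a polynomial ring, and we bound their contribution by passing
to initial modules.

A version of Poonen's sieve \cite{Po} in growing dimension then lets us condition
on smoothness. Finally, Shen's resultant criterion \cite{Sh} converts the law of
the module into the law of the eigenvalues.

\subsection{Calabi--Yau hypersurfaces}

When $k=0$, the group $\Phi_X$ has dimension one. Its height is $1$ exactly when
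$P_X$ has a unit root, which is then unique.

\begin{thm}[Heights of Calabi--Yau hypersurfaces]\label{thm:CY}
Suppose $k=0$. For every $h\geq1$,
\[
\lim_{n\to\infty}\Prob(\Phi_{X_n}\text{ has height }h)=(p-1)p^{-h}.
\]
Conditional on height $1$, the unit root converges in distribution to Haar
measure on $\Z_p^\times$.
\end{thm}

Batubara--Garzella--Pan \cite[Heuristic 7.2]{BGP} use geometric decay with ratio
$1/p$ as a heuristic for quartic surfaces. Theorem \ref{thm:CY} proves it in the
limit of large dimension. Kawakami--Takamatsu--Yoshikawa \cite{KTY} constructed
Calabi--Yau hypersurfaces of every height over $\overline\F_p$, and of every even
height over $\F_2$. By Theorem \ref{thm:CY}, every finite height occurs over
$\F_p$ itself, in all sufficiently large dimensions.

\subsection{Further directions}

Our results require the dimension to grow, and they leave the questions of
\cite{CEZB} about curves open. The character sum estimate needs $N$ to be much
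smaller than the number of coefficients of $f$, which fails in fixed dimension.
The range $d\leq Cn$ is a natural next case. We have treated only prime fields of
odd order. For $p=2$ the Hasse--Witt matrix is linear in $f$, and the proofs of
Proposition \ref{prop:sums} and Lemma \ref{lem:count} do not apply.

\subsection{Outline of the paper}

Section \ref{sec:prelim} gives the presentation of $M(X)$ and the probabilistic
results that we quote. Section \ref{sec:sums} proves the character sum estimate.
Section \ref{sec:HW} computes surjection moments modulo $V$, and Section
\ref{sec:lift} lifts them to all finite modules. Section \ref{sec:smooth} treats
smoothness. The main theorems are deduced in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

We write $S=\F_p[x_1,\ldots,x_n]$, with graded pieces $S_j$ of dimension $N_j$, so
that $N=N_k$. We put $\ee(t)=\exp(2\pi it)$ and $\one=(1,\ldots,1)$. The degree of
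an exponent vector $w$ is $|w|=\sum_iw_i$. We always assume that $n$ is large.

\subsection{A presentation of the Cartier module}

Let $X$ be a smooth hypersurface of degree $d$. We use the following standard
facts. The module $M(X)$ is $V$-adically complete, $V$ is injective on it, and
$M(X)/VM(X)=H^{n-2}(X,\cO_X)$, where $F$ acts as the Hasse--Witt operator. It is
the module of $p$-typical curves on $\Phi_X$ \cite{AM}. Its quotient by torsion is
a finitely generated $\Z_p$-module, on which the eigenvalues of $F$ are the roots
of $P_X$ of valuation less than $1$ \cite[II.2--II.3]{Il}, \cite{KM}.

Let
\[
J=\{u\in\Z_{>0}^n:|u|=d\},\qquad \#J=N.
\]
For $f\in S_d$, let $\tilde f=\sum_wt_wx^w$ be the lift with all
$t_w\in\{1,\ldots,p\}$. Define integer $J\times J$ matrices $\alpha_s$ and
$\gamma_s$ by
\begin{equation}\label{eq:gamma}
\alpha_s(u,v)=[x^{p^sv-u}]\,\tilde f^{\,p^s-1},\qquad
\sum_{s\geq0}\alpha_sT^s=\Bigl(1-\sum_{s\geq1}\gamma_sT^s\Bigr)^{-1}.
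\end{equation}
By \cite[Lemma 5]{Vl}, the matrix $\gamma_s$ is divisible by $p^{s-1}$. Let $M_f$
be the $R$-module with generators $e_u$, $u\in J$, and relations
\begin{equation}\label{eq:relations}
Fe_v=\sum_{s\geq1}\sum_{u\in J}p^{1-s}\gamma_s(u,v)\,V^{s-1}e_u,\qquad v\in J.
\end{equation}

\begin{lemma}\label{lem:presentation}
If $f$ defines a smooth hypersurface $X$, then $M_f\cong M(X)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{St}, $\Phi_X$ is the reduction of the formal group law over
$\Z_{(p)}$ whose logarithm has components
\[
\sum_{m\geq1}\sum_{v\in J}m^{-1}\bigl([x^{mv-u}]\tilde f^{\,m-1}\bigr)\,T_v^m,
\qquad u\in J.
\]
Represent a $p$-typical curve on this group by the sequence $(y_s)_{s\geq0}$ for
which its logarithm is $\sum_sp^{-s}y_sT^{p^s}$. Then
\[
F(y_0,y_1,\ldots)=(y_1,y_2,\ldots),\qquad V(y_0,y_1,\ldots)=(0,py_0,py_1,\ldots).
\]
The $p$-typical part of the $v$-th coordinate curve is the sequence of $v$-th
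columns of the $\alpha_s$. These curves satisfy \eqref{eq:relations}, because
$\alpha_{s+1}=\sum_{i=1}^{s+1}\alpha_{s+1-i}\gamma_i$. Their reductions form a
basis of $M(X)/VM(X)$, so we obtain a surjection $M_f\to M(X)$.

By \eqref{eq:relations}, the $e_u$ span $M_f/VM_f$ over $\F_p$. Hence
$\#(M_f/V^jM_f)\leq p^{jN}=\#(M(X)/V^jM(X))$ for all $j$. Both modules are
$V$-adically complete, so the surjection is an isomorphism.
\end{proof}

The quotient $M_f/VM_f$ depends only on the Hasse--Witt matrix
$A=\gamma_1\bmod p$.

Let $G$ be a finite $R$-module. Then $V$ is nilpotent on $G$. We say that a tuple
$g\in G^J$ \emph{extends} if it satisfies \eqref{eq:relations}, that is, if
$e_u\mapsto g_u$ defines a homomorphism $M_f\to G$. This homomorphism is
surjective exactly when the $g_u$ span $G/VG$ over $\F_p$.

\subsection{Surjection moments}

For any module $M$, a pair of maps to $G$ is a map to $G^2$. Therefore
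\begin{equation}\label{eq:second}
\#\Sur(M,G)^2\leq\sum_{H\subseteq G^2}\#\Sur(M,H),
\end{equation}
where $H$ runs over submodules.

\begin{prop}\label{prop:moments}
Let $\Lambda$ be a finite commutative ring. The cokernel of a uniformly random
$m\times m$ matrix over $\Lambda$ converges in distribution as $m\to\infty$, to a
law $\mu_\Lambda$. If random finite $\Lambda$-modules $M_n$ satisfy
$\E\,\#\Sur(M_n,G)\to1$ for every finite $\Lambda$-module $G$, then $M_n$ converges
in distribution to $\mu_\Lambda$.
\end{prop}

\begin{proof}
For the cokernel, the expected number of surjections onto $G$ is
$\#\Sur(\Lambda^m,G)/|G|^m$. This is at most $1$ and tends to $1$. Taking $G$
simple shows that the laws of the cokernels are tight. By \eqref{eq:second}, any
subsequential limit has all moments equal to $1$. Sawin \cite[Theorem 1.3]{Saw}
proves that if the moments of a sequence of laws converge to those of a law whose
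moments are $O(|G|^{O(1)})$, then the sequence converges to that law. Both
assertions follow.
\end{proof}

\subsection{Resultants and root statistics}

Let $\Sigma$ be a finite set of monic irreducible polynomials over $\F_p$, not
containing $x$. Let $\mathcal P^\Sigma$ be the set of monic polynomials over $\Z_p$
whose reductions are products of members of $\Sigma$. For monic $P\in\Z_p[x]$, let
$P^\Sigma$ be its largest factor in $\mathcal P^\Sigma$. Let $B_n$ be an additive
Haar random $n\times n$ matrix over $\Z_p$. The following statement is Shen's
resultant distribution theorem \cite[Theorem 1.5]{Sh}, combined with the
properties of Haar matrices in \cite[Section 4]{Sh} and \cite[Theorem 6.2]{SV}.

\begin{thm}\label{thm:shen}
Let $Q_n$ be random elements of $\mathcal P^\Sigma$. Suppose that each moment of
$\deg Q_n$ is bounded. Suppose also that, for every $Z\in\mathcal P^\Sigma$, the
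variables $\val\Res(Q_n,Z)$ and $\val\det Z(B_n)$ have the same limiting
distribution. Let $U\subseteq\prod_i\cO_{K_i}^{\times,\mathrm{new}}$ be clopen, and
assume that all coordinates of its points reduce to roots of members of $\Sigma$.
Then $\mathcal N_U(Q_n)$ and $\mathcal N_U(\det(x-B_n))$ have the same limiting
distribution, and $\E\,\mathcal N_U(Q_n)\to\int_U\rho^{(\infty)}_{K_1,\ldots,K_m}$.
\end{thm}

\section{Character sums for higher Hasse--Witt matrices}\label{sec:sums}

In Sections \ref{sec:sums}--\ref{sec:lift}, the form $f$ is uniformly random in a
linear subspace $\mathcal L_n\subseteq S_d$ of codimension at most $n^2$. This
freedom is needed for the sieve in Section \ref{sec:smooth}.

Call a quantity \emph{negligible} if it is $O(\exp(-e^{cn}))$ for some constant
$c>0$. Since $k=o(n)$, we have $N=e^{o(n)}$. So a negligible quantity remains
negligible after multiplication by $\exp(O(n^2N^2))$.

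\begin{prop}[Character sum estimate]\label{prop:sums}
Fix $\sigma\geq1$. Let $\lambda_1,\ldots,\lambda_\sigma$ be integer $J\times J$
matrices. Suppose that for some $z\in\Z_{\geq0}^n$,
\begin{equation}\label{eq:nontrivial}
\sum_{p^\sigma v-u=z}\lambda_\sigma(u,v)\not\equiv0\pmod p .
\end{equation}
Put $\Theta=p^{-\sigma}\sum_{s\leq\sigma}\sum_{u,v}\lambda_s(u,v)\gamma_s(u,v)$.
Then $\E\,\ee(\Theta)$ is negligible, uniformly in the $\lambda_s$ and in
$\mathcal L_n$.
\end{prop}

\subsection{Isolated tuples of monomials}

Put $D=(p-1)(2\sigma-1)\geq2$. We fix a vector $\kappa=(\kappa_1,\ldots,\kappa_D)$
of powers of $p$ with $\kappa_1=1$, as follows. If $\sigma=1$, all entries are $1$.
If $\sigma\geq2$, the entry $1$ occurs $2p-1$ times, each of
$p,\ldots,p^{\sigma-2}$ occurs $2p-2$ times, and $p^{\sigma-1}$ occurs $p-2$ times.
Then $\sum_j\kappa_j=p^\sigma-1$. Whenever $p^a>1$ is an entry, $p^{a-1}$ occurs at
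least $p$ times.

\begin{lemma}\label{lem:tuples}
Let $z=p^\sigma v_0-u_0$ have nonnegative coordinates, where $u_0,v_0\in J$. There
are a set $\mathcal T$ of size at least $e^{cn}$, with $c=c(p,\sigma)>0$, and
pairwise distinct vectors $w_{\tau,j}\in\Z_{\geq0}^n$ of degree $d$, for
$\tau\in\mathcal T$ and $1\leq j\leq D$, with the following properties.
\begin{enumerate}
\item $\sum_j\kappa_jw_{\tau,j}=z$ for every $\tau$.
\item Let $\tau_1,\ldots,\tau_D\in\mathcal T$, let $1\leq s\leq\sigma$, and let
$\kappa'\in\Z_{\geq0}^D$ have sum $p^s-1$. If
$\sum_j\kappa'_jw_{\tau_j,j}=p^sv-u$ for some $u,v\in J$, then $s=\sigma$,
$\kappa'=\kappa$ and $\tau_1=\cdots=\tau_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa^\perp\subset\Z^D$ be the lattice orthogonal to $\kappa$, and let
$\mathcal Y$ be the set of its elements with all coordinates at least $-1$. Write
$\epsilon_j$ for the standard basis of $\Z^D$. The vectors
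$\delta_j=\kappa_j\epsilon_1-\epsilon_j$ lie in $\mathcal Y$ and generate
$\kappa^\perp$.

Each $-\delta_j$ is a sum of elements of $\mathcal Y$, by induction on $\kappa_j$.
Indeed, if $\kappa_j=1$, then $-\delta_j\in\mathcal Y$. Otherwise choose a set $I$
of $p$ indices $l$ with $\kappa_l=\kappa_j/p$, and write
\[
-\delta_j=\Bigl(\epsilon_j-\sum_{l\in I}\epsilon_l\Bigr)+\sum_{l\in I}(-\delta_l).
\]
It follows that every $y\in\kappa^\perp$ is a sum of $O(\|y\|)$ elements of
$\mathcal Y$. It also follows that there is a fixed $D\times C$ matrix $Y$ whose
columns lie in $\mathcal Y$, generate $\kappa^\perp$, and sum to zero.

We describe a tuple $(w_1,\ldots,w_D)$ by the $D\times n$ array with rows
$w_j-\one$. We need entries at least $-1$ and row sums equal to $k$. Property (1)
says that column $i$ has scalar product $z_i-(p^\sigma-1)$ with $\kappa$.

There are at most $2k$ indices $i$ with $z_i\neq p^\sigma-1$. For these, take
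column $i$ to be $(z_i-1,-1,\ldots,-1)$. The sum $y_0$ of these columns satisfies
$\|y_0\|=O(k)$ and $\kappa\cdot y_0=(p^\sigma-1)k$. Thus $(k,\ldots,k)-y_0$ lies in
$\kappa^\perp$ and is a sum of $O(k)$ elements of $\mathcal Y$. Use these as
further columns, and set all other columns to zero. This array meets the
requirements above, and at least $n/2$ of its columns are zero.

Among the zero columns, choose $m=\lfloor n/(2C)\rfloor$ disjoint blocks of $C$
columns. For $\tau\in\{0,1\}^m$, insert $Y$ in each block $b$ with $\tau(b)=1$.
This defines vectors $w_{\tau,j}$ of degree $d$ satisfying (1). Since $k=o(m)$, a
greedy choice gives a set $\mathcal T\subset\{0,1\}^m$ of size at least $2^{m/2}$
whose words have weights and mutual Hamming distances greater than $2k$.

Now let $\kappa'\in\Z^D$ be nonzero, and suppose that
$\sum_j\kappa'_j(w_{\tau_j,j}-\one)$ has at most $2k$ nonzero coordinates. We claim
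that $\kappa'$ is a multiple of $\kappa$ and that all $\tau_j$ are equal. Call a
block clean if it contains none of these coordinates. For a clean block $b$, the
vector $(\kappa'_j\tau_j(b))_j$ is orthogonal to the columns of $Y$, so it is a
multiple of $\kappa$. Choose $j$ with $\kappa'_j\neq0$, and a clean block with
$\tau_j(b)=1$. For this block the multiple is nonzero. Hence $\tau_l(b)=1$ for all
$l$, and $\kappa'$ is a multiple of $\kappa$. It follows that the words
$\tau_1,\ldots,\tau_D$ agree on every clean block, and so they are equal. This
proves the claim.

In (2), the claim applies because
$\sum_j\kappa'_j(w_{\tau_j,j}-\one)=p^s(v-\one)-(u-\one)$. We get
$\kappa'=\kappa'_1\kappa$, and comparing sums gives $\kappa'_1=1$ and $s=\sigma$.

Finally, the claim with $\kappa'=\epsilon_j-\epsilon_l$ shows that
$w_{\tau,j}\neq w_{\tau',l}$ for $j\neq l$. For $\tau\neq\tau'$ we have
$w_{\tau,j}\neq w_{\tau',j}$, because no row of $Y$ is zero.
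\end{proof}

\subsection{Proof of the character sum estimate}

The last step below is the bound of Babai--Nisan--Szegedy \cite{BNS} for the
generalized inner product.

\begin{proof}[Proof of Proposition \ref{prop:sums}]
The uniform measure on $\mathcal L_n$ has density
$\sum_{\ell\in\mathcal L_n^\perp}\ee(\ell(f)/p)$ with respect to the uniform measure
on $S_d$. This sum has at most $p^{n^2}$ terms. So it suffices to bound
$\E\,\ee(\Theta+\ell(f)/p)$ for a linear functional $\ell$, with the $t_w$
independent and uniform.

Take the vectors of Lemma \ref{lem:tuples} for the given $z$. Write
$t_{\tau,j}=t_{w_{\tau,j}}$, and divide these variables into $D$ groups according
to $j$. Condition on all other $t_w$.

An entry $\alpha_s(u,v)$ is a sum of terms
\[
\frac{(p^s-1)!}{\prod_wm_w!}\prod_wt_w^{m_w},\qquad
\sum_wm_w=p^s-1,\qquad\sum_wm_ww=p^sv-u .
\]
If the multinomial coefficient has valuation $\nu$, then by Legendre's formula the
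base $p$ digit sums of the $m_w$ add up to $(p-1)(s+\nu)$. So the term involves at
most $(p-1)(s+\nu)$ variables. By \eqref{eq:gamma},
\[
\gamma_s=\sum_{r\geq1}\ \sum_{\substack{s_1+\cdots+s_r=s\\ s_i\geq1}}
(-1)^{r-1}\alpha_{s_1}\cdots\alpha_{s_r}.
\]
Expand these products without collecting terms. A term of $\gamma_s$ whose
coefficient has valuation $\nu$ again involves at most $(p-1)(s+\nu)$ variables.
Terms with $\nu\geq\sigma$ contribute integers to $\Theta$ and may be dropped. Each
remaining term involves at most $D$ variables, counting the conditioned ones.

Consider a remaining term which involves a variable from every group. It involves
exactly one from each group, and no other variable. Lemma \ref{lem:tuples}(2)
applies to its first factor. Hence $s_1=\sigma$, so $r=1$, and the term is
\[
\frac{(p^\sigma-1)!}{\prod_j\kappa_j!}\prod_jt_{\tau,j}^{\kappa_j}
\]
for some $\tau$. This term occurs in $\gamma_\sigma(u,v)$ exactly when
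$p^\sigma v-u=z$. Its coefficient has valuation $D/(p-1)-\sigma=\sigma-1$. Also
$t^{\kappa_j}\equiv t\pmod p$. By \eqref{eq:nontrivial}, we conclude that
\[
\Theta+\frac{\ell(f)}p\equiv
\frac ap\sum_{\tau\in\mathcal T}\prod_{j=1}^Dt_{\tau,j}+\sum_{j=1}^D\Theta_j\pmod 1,
\]
where $p\nmid a$ and $\Theta_j$ does not depend on the $j$-th group. The linear
terms are absorbed in the $\Theta_j$ because $D\geq2$.

Apply the Cauchy--Schwarz inequality once for each group. This removes all the
$\Theta_j$. With $t'$ an independent copy of $t$, we obtain
\[
\bigl|\E\,\ee(\Theta+\ell(f)/p)\bigr|^{2^D}
\leq\E\,\ee\Bigl(\frac ap\sum_\tau\prod_j(t_{\tau,j}-t'_{\tau,j})\Bigr)
=\bigl(1-(1-1/p)^{D-1}\bigr)^{\#\mathcal T}.
\]
The right side is negligible.
\end{proof}

Let $y_z$, for $z\in\Z_{\geq0}^n$, be independent uniform elements of $\F_p$. Put
$y_z=0$ if $z$ has a negative coordinate, and define $A^*(u,v)=y_{pv-u}$.

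\begin{cor}\label{cor:model}
The total variation distance between $A$ and $A^*$ is negligible.
\end{cor}

\begin{proof}
The entries of $A$ are the coefficients $[x^z]f^{p-1}$, for at most $N^2$ vectors
$z\geq0$, together with zeros. By the case $\sigma=1$ of Proposition
\ref{prop:sums}, every nontrivial Fourier coefficient of their joint law is
negligible. There are at most $p^{N^2}$ of them.
\end{proof}

\section{Surjection moments of the Hasse--Witt matrix}\label{sec:HW}

Let $J_0$ be the set of $u\in J$ with all $u_i\leq p$. It has the following
property, for every $\sigma\geq1$:
\begin{equation}\label{eq:unique}
\text{if $u\in J_0$ and $v\in J$, then $p^\sigma v-u\geq0$, and no other pair in
$J^2$ gives this vector.}
\end{equation}
Indeed, another such pair $(u',v')$ has $u'\equiv u\pmod{p^\sigma}$. This forces
$u'\geq u$, and hence $u'=u$.

Call $g\in G^J$ \emph{good} if the $g_u$ with $u\in J_0$ span $G/VG$. Let
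$\Sur^+(M_f,G)$ be the set of surjections given by good tuples, and let
$\Sur^-(M_f,G)$ be the set of all other surjections.

\begin{prop}\label{prop:HW}
Suppose $k\geq1$. Uniformly over modules $G$ with $VG=0$ and
$\dim_{\F_p}G\leq k\sqrt n$,
\[
\E\,\#\Sur^+(M_f,G)\longrightarrow1,\qquad\E\,\#\Sur^-(M_f,G)\longrightarrow0 .
\]
\end{prop}

\subsection{Counting graded modules}

Every $h\in S_k^r$ has a unique expression
\[
h=\sum_\rho x^\rho\,h_\rho(x_1^p,\ldots,x_n^p),\qquad\rho\in\{0,\ldots,p-1\}^n,
\]
where $h_\rho\in S_j^r$ when $|\rho|=k-pj$. Let $I(h)\subseteq S^r$ be the graded
submodule generated by the $h_\rho$. Let $\mathcal B_r$ be the set of nonzero $h$
such that $h_\rho=0$ whenever $|\rho|=k$.

\begin{lemma}\label{lem:count}
Uniformly for $1\leq r\leq k\sqrt n$,
\[
p^{k^2n}\sum_{h\in\mathcal B_r}p^{-\dim I(h)_k}\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
The set $\mathcal B_r$ is empty if $k<p$, so assume $k\geq3$. Put
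$\Gamma=(n/(512k))^{k/3}$. For $3\leq k=o(n)$, the ratio $\Gamma/k^2$ increases
with $k$. Thus $\Gamma\geq ck^2n$ for an absolute constant $c>0$.

For $1\leq j\leq k/3$ we have $\binom{n-j}{k-j}\geq(n/k)^{k-j}$ and
\[
N_j\leq(2n)^j/j!\leq(2n/k)^je^k\leq4^k(n/k)^j.
\]
Consequently,
\begin{equation}\label{eq:ratio}
2^{-k}\binom{n-j}{k-j}\geq\Gamma N_j .
\end{equation}

Let $I=I(h)$ with $h\in\mathcal B_r$. It is nonzero and generated in degrees $j$
with $1\leq j\leq k/p$. All sums over $j$ below have this range. Let $I'$ be the
initial module of $I$ for a fixed monomial order. It has the same Hilbert function
as $I$. Let $\nu_j$ be the number of minimal monomial generators of $I'$ in degree
$j$. Elements of $I$ with these leading terms generate $I$. Hence at most
$p^{r\sum_j\nu_jN_j}$ modules $I$ have a given sequence $(\nu_j)$.

Let $m_j$ be the number of $\rho\in\{0,\ldots,p-1\}^n$ with $|\rho|=k-pj$. A given
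$I$ arises from at most $p^{\sum_jm_j\dim I_j}$ elements $h$.

Write $\epsilon_1,\ldots,\epsilon_r$ for the basis of $S^r$. The sum
$\sum_jm_j\dim I_j$ counts the monomials $x^b\epsilon_i$ of degree $k$ with
$x^{\lfloor b/p\rfloor}\epsilon_i\in I'$. All of these lie in $I'_k$. We exhibit
further monomials of $I'_k$. Take a minimal generator $x^\mu\epsilon_i$ of degree
$j$, and multiply it by a squarefree monomial of degree $k-j$ coprime to $x^\mu$.
There are at least $\binom{n-j}{k-j}$ choices. The product $x^b\epsilon_i$ has
$\lfloor b/p\rfloor=\lfloor\mu/p\rfloor$. Since $x^{\lfloor\mu/p\rfloor}$ properly
divides $x^\mu$, minimality shows that this product has not been counted. A
monomial of degree $k$ has at most $2^k$ divisors, so \eqref{eq:ratio} gives
\[
\dim I_k-\sum_jm_j\dim I_j\geq\Gamma\sum_j\nu_jN_j .
\]
We have $r\leq\Gamma/2$ and $N_j\geq n$. Therefore
\[
\sum_{h\in\mathcal B_r}p^{-\dim I(h)_k}
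\leq\sum_{(\nu_j)\neq0}p^{-(\Gamma-r)\sum_j\nu_jN_j}
\leq2k\,p^{-n\Gamma/2}.
\]
The lemma follows from $\Gamma\geq ck^2n$.
\end{proof}

\subsection{Proof of the moment estimate}

\begin{proof}[Proof of Proposition \ref{prop:HW}]
Both counts are functions of $A$ bounded by $|G|^N$. By Corollary \ref{cor:model},
we may replace $A$ by $A^*$. A tuple $g$ then extends exactly when
\begin{equation}\label{eq:modV}
\sum_uy_{pv-u}\,g_u=Fg_v\qquad\text{for all }v\in J.
\end{equation}
Let $H\subseteq G$ be the $\F_p$-span of the $g_u$ with $u\in J_0$. By
\eqref{eq:unique}, the terms with $u\in J_0$ contribute a uniform element of $H^J$
to the left side of \eqref{eq:modV}, independent of the other terms.

If $g$ is good, it therefore extends with probability $|G|^{-N}$. The proportion of
tuples which are not good is at most $|G|\,p^{-\#J_0}$. This tends to zero because
$\#J_0\geq\binom nk$. The first assertion follows.

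Now suppose that $g$ spans $G$ but $H\neq G$. Identify the vector space $G/H$ with
$\F_p^r$, and put
\[
h=\sum_{|b|=k}(g_{\one+b}\bmod H)\,x^b\in\mathcal B_r .
\]
Encode the left side of \eqref{eq:modV} modulo $H$ as an element of $S_k^r$ in the
same way. For $u=\one+\rho+p\mu$ and $v=\one+a$, we have
$pv-u=(p-1)\one-\rho+p(a-\mu)$. This is nonnegative exactly when $a\geq\mu$. So the
encoded left side is
\[
\sum_\rho Y_\rho h_\rho,\qquad
Y_\rho=\sum_{|a'|=k-j}y_{(p-1)\one-\rho+pa'}\,x^{a'}\quad(|\rho|=k-pj).
\]
The $Y_\rho$ are independent uniform forms, so this sum is uniform on $I(h)_k$.
Hence $g$ extends with probability at most $|H|^{-N}p^{-\dim I(h)_k}$. At most
$|H|^N$ tuples $g$ give the same pair $(H,h)$, and there are at most $p^{k^2n}$
subspaces $H$. The second assertion now follows from Lemma \ref{lem:count}.
\end{proof}

As in \cite[Section 5]{Sh}, allowing the target to grow controls algebraic
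multiplicities.

\begin{cor}\label{cor:degree}
Suppose $k\geq1$, and fix a monic irreducible $\varphi\in\F_p[x]$. Each moment of
the multiplicity of $\varphi$ in $\det(x-A)$ is bounded as $n\to\infty$.
\end{cor}

\begin{proof}
Put $q=p^{\deg\varphi}$. If the multiplicity is at least $j$, then $M_f/VM_f$ has a
$\varphi$-primary quotient $G$ of length $j$. There are then at least $\#\Aut G$
surjections onto $G$. For $j\deg\varphi\leq k\sqrt n$, Proposition \ref{prop:HW}
bounds the probability of this event by
\[
\sum_G\frac2{\#\Aut G}=2q^{-j}\prod_{i=1}^j(1-q^{-i})^{-1}\leq4q^{-j},
\]
where we used the mass formula of \cite{CL}. The multiplicity is always at most
$N\leq n^k$. So the larger values contribute $O(n^{km}p^{-k\sqrt n})=o(1)$ to the
$m$-th moment.
\end{proof}

\section{From the Hasse--Witt matrix to the Cartier module}\label{sec:lift}

We first show that, for a good tuple, the relations beyond the first level behave
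uniformly and independently of $A$. Here $k=0$ is allowed.

\begin{prop}\label{prop:lift}
Fix a finite $R$-module $G$. Let $g\in G^J$ be good, with image $\bar g$ in
$(G/VG)^J$, and let $\Omega$ be an event determined by $A$. Then
\[
\Prob(g\text{ extends},\ \Omega)-|VG|^{-N}\,\Prob(\bar g\text{ extends},\ \Omega)
\]
is negligible, uniformly in $g$ and $\Omega$.
\end{prop}

\begin{proof}
Let $\Delta\in G^J$ be the right side of \eqref{eq:relations} minus the left side,
evaluated at $g$. The indicator that $g$ extends is
$|G|^{-N}\sum_\chi\chi(\Delta)$, where $\chi=(\chi_v)$ runs over the characters of
$G^J$. The characters trivial on $(VG)^J$ contribute $|VG|^{-N}$ times the
indicator that $\bar g$ extends.

For any other $\chi$, let $\sigma\geq2$ be minimal such that $\chi$ is trivial on
$(V^\sigma G)^J$. It is bounded in terms of $G$. For $s\leq\sigma$ we have
$p^{\sigma-s+1}V^{s-1}=F^{\sigma-s+1}V^\sigma$. Hence there are integers
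$\lambda_s(u,v)$ with
\[
\chi_v(V^{s-1}g_u)=\ee\bigl(\lambda_s(u,v)/p^{\sigma-s+1}\bigr).
\]
Then $\chi(\Delta)$ is a constant of modulus one times $\ee(\Theta)$, with $\Theta$
as in Proposition \ref{prop:sums}. Since $g$ is good, the elements
$V^{\sigma-1}g_u$ with $u\in J_0$ span $V^{\sigma-1}G/V^\sigma G$. So
$\lambda_\sigma(u,v)\not\equiv0\pmod p$ for some $u\in J_0$ and $v\in J$. By
\eqref{eq:unique}, condition \eqref{eq:nontrivial} holds.

The indicator of $\Omega$ is a combination of at most $p^{N^2}$ characters of $A$,
with coefficients of modulus at most one. Multiplying by such a character changes
only $\lambda_1$. Since $\sigma\geq2$, Proposition \ref{prop:sums} still applies.
\end{proof}

\begin{thm}\label{thm:subspace}
Suppose $k\geq1$. For every finite quotient ring $\Lambda$ of $R$, the module
$M_f\otimes_R\Lambda$ converges in distribution to $\mu_\Lambda$.
\end{thm}

\begin{proof}
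Put $\bar\Lambda=\Lambda/V\Lambda$ and $\bar M=M_f\otimes_R\bar\Lambda$. Let $\Omega$
be the event that the $e_u$ with $u\in J_0$ span $\bar M$ over $\F_p$. It is
determined by $A$.

If $\Omega$ fails, some nonzero linear functional $\psi$ on $\bar M$ kills these
$e_u$. It factors through the module homomorphism
\[
\bar M\longrightarrow\Hom_{\F_p}(\bar\Lambda,\F_p),\qquad
m\longmapsto\bigl(a\mapsto\psi(am)\bigr).
\]
The surjection from $M_f$ onto the image of this map is therefore not good. There
are only finitely many possible images, so $\Prob(\Omega)\to1$ by Proposition
\ref{prop:HW}.

Let $G$ be a finite $\Lambda$-module. On $\Omega$, every surjection from $M_f$ onto
$G$ or $G/VG$ is good. Sum Proposition \ref{prop:lift} over all good $g$. Each good
$\bar g$ has $|VG|^N$ lifts, so
\[
\E\bigl[\#\Sur(M_f,G)\,1_\Omega\bigr]=\E\bigl[\#\Sur(M_f,G/VG)\,1_\Omega\bigr]+o(1).
\]
By Proposition \ref{prop:HW} and \eqref{eq:second}, the variable
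$\#\Sur(M_f,G/VG)$ has mean tending to $1$ and bounded second moment. By the
Cauchy--Schwarz inequality, the right side tends to $1$. Now apply Proposition
\ref{prop:moments} to $M_f\otimes_R\Lambda$ conditioned on $\Omega$.
\end{proof}

\section{Smoothness in growing dimension}\label{sec:smooth}

Poonen's theorem \cite{Po} concerns a fixed ambient space. We adapt its proof to
the present range, where $d$ is only about $n$.

\begin{prop}\label{prop:smooth}
Let $\mathcal E_n\subseteq S_d$. Suppose that
$\Prob(f\in\mathcal E_n\mid f\in\mathcal L_n)\to\theta$ for every sequence of subspaces
$\mathcal L_n$ of codimension at most $n^2$. Then, for uniform $f\in S_d$,
\[
\Prob(f\in\mathcal E_n\text{ and $f$ defines a smooth hypersurface})
\longrightarrow\theta\eta_0 .
\]
In particular, the probability of $\mathcal E_n$ conditional on smoothness tends to
$\theta$.
\end{prop}

\begin{lemma}\label{lem:tail}
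For uniform $f\in S_d$ and fixed $E\geq1$, the probability that $f$ has a singular
closed point of degree greater than $E$ is at most $p^{-E}+o(1)$.
\end{lemma}

\begin{proof}
Put $t=\lfloor(d-1)/p\rfloor$. Let $P$ be a closed point of degree $e>1$, with
residue field $L$. In a standard affine chart containing $P$, let $W\subseteq L$ be
the $\F_p$-span of $1$ and the coordinates of $P$. Put $r=\dim W\geq2$ and
$h(P)=\dim W^t$, where $W^t$ is the span of the $t$-fold products. These numbers
do not depend on the chart. We first show that
\begin{equation}\label{eq:kneser}
h(P)\geq\min(e,\,tr/2).
\end{equation}
The linear Kneser theorem \cite{HLX} states that nonzero subspaces
$W_1,W_2\subseteq L$ satisfy $\dim W_1W_2\geq\dim W_1+\dim W_2-\dim H$, where $H$ is
the subfield stabilizing $W_1W_2$. Suppose $W^{j+1}\neq L$, and let $H$ be its
stabilizer. Then $H\neq L$, and $W$ generates $L$, so $\dim WH\geq2\dim H$. The
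theorem applied to $W^jH$ and $WH$ gives $\dim W^{j+1}\geq\dim W^j+r/2$. This proves
\eqref{eq:kneser}.

On the chart $x_n=1$, write as in \cite{Po}
\[
f=f_0+\sum_{i<n}x_ig_i^p+g_n^p ,
\]
with $f_0,g_1,\ldots,g_n$ independent and uniform of degrees at most
$d,t,\ldots,t$. The singular locus is cut out by $f_i=\partial_if_0+g_i^p$ for
$i<n$, and by $f_n=f$. Reveal $f_0,g_1,\ldots,g_n$ in order. Given the earlier
choices, $f_i$ vanishes on a given irreducible variety containing $P$ with
probability at most $p^{-h(P)}$. Indeed, two choices of $g_i$ for which it does so
agree at $P$. The same holds in the other charts. Put $h_0=2n\log_pd$. We
distinguish three types of points.

\emph{Type 1: $h(P)=e$.} Such a point is singular with probability at most
$p^{-ne}$. There are at most $2p^{(n-1)e}$ points of degree $e$. The total over
$e>E$ is at most $p^{-E}$.

\emph{Type 2: $h(P)\geq h_0$.} By B\'ezout's theorem, the zero set of
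$f_1,\ldots,f_{i-1}$ has at most $d^n$ irreducible components. So, outside an event
of probability $nd^np^{-h_0}=nd^{-n}$, no $f_i$ vanishes on such a component
containing a point of type 2. The components containing points of type 2 then drop
in dimension at each step, and none remains after $n$ steps. Summing over the $n$
charts gives $o(1)$.

\emph{Type 3: $h(P)<\min(e,h_0)$.} By \eqref{eq:kneser}, we have $h(P)\geq t$ and
$r\leq2h_0/t=O(\log n)$. The point $P$ lies in an $\F_p$-rational linear subspace
$\Pi\cong\mathbb P^{r-1}$, and there are at most $p^{rn}$ such subspaces. Fix one, and
choose coordinates in which it is $x_{r+1}=\cdots=x_n=0$. The restrictions to $\Pi$
of $\partial_{r+1}f,\ldots,\partial_nf$ are independent uniform forms of degree
$d-1\geq t$. By the B\'ezout argument just given, any $r$ of them have a common
zero of type 3 with probability at most $rd^rp^{-t}\leq p^{-t/2}$. There are
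$\lfloor n/r\rfloor-1$ disjoint groups of $r$ forms. So the total contribution is
at most
\[
\sum_{2\leq r\leq 2h_0/t}p^{\,rn-(\lfloor n/r\rfloor-1)t/2}=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Fix $E$, and let $\xi$ be the number of singular closed points of degree at most
$E$. The first-order neighborhoods of $m$ geometric points impose independent
conditions on forms of degree at least $2m-1$. To see this, separate one point from
the others by a product of $m-1$ squares of linear forms. Thus, for fixed $j$,
singularity at $j$ given points $P$ of degree at most $E$ defines a subspace of
codimension $n\sum\deg P\leq n^2$. On these subspaces, $\mathcal E_n$ has probability
$\theta+o(1)$ uniformly, by hypothesis. Moreover,
\[
\sum_{\deg P\leq E}p^{-n\deg P}\longrightarrow a_E:=\sum_{e\leq E}\frac1{e(p^e-1)},
\]
and the individual terms on the left tend to zero. Hence
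$\E\bigl[\binom\xi j1_{\mathcal E_n}\bigr]\to\theta a_E^j/j!$ for each $j$. The
Bonferroni inequalities give $\Prob(\mathcal E_n,\ \xi=0)\to\theta e^{-a_E}$. Now let
$E\to\infty$, using Lemma \ref{lem:tail} and $e^{-a_E}\to\eta_0$. The last assertion
follows by comparison with the case $\mathcal E_n=S_d$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

In this section we write $M=M(X_n)$.

\begin{proof}[Proof of Theorem \ref{thm:cartier}]
By Theorem \ref{thm:subspace}, the event $M_f\otimes_R\Lambda\cong G$ satisfies the
hypothesis of Proposition \ref{prop:smooth} with $\theta=\mu_\Lambda(G)$. Lemma
\ref{lem:presentation} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roots}]
Let $\Sigma$ be the set of minimal polynomials of the nonzero elements of the
residue fields of $K_1,\ldots,K_m$. Then
$\mathcal N_U(P_{X_n})=\mathcal N_U(P_{X_n}^\Sigma)$. Let $Z_0\in\Z[x]$ be a monic lift
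of the product of the members of $\Sigma$.

The Fitting decompositions of the finite modules $M/V^jM$ give $M=M'\oplus M''$,
where $Z_0(F)$ is topologically nilpotent on $M'$ and invertible on $M''$. Since
$Z_0(0)$ is a unit, $F$ is invertible on $M'$. Therefore $p$ is injective on $M'$
and $pM'=VM'$. So $M'$ is a free $\Z_p$-module of rank $\dim M'/VM'$. The
eigenvalues of $F$ on $M'$ reduce to roots of $Z_0$, and those on $M''$ modulo
torsion do not. Hence
\begin{equation}\label{eq:charpoly}
P_{X_n}^\Sigma=\det(x-F\mid M').
\end{equation}
The degree of this polynomial is the degree of the $\Sigma$-part of $\det(x-A)$.
Its moments are bounded by Corollary \ref{cor:degree}, because the probability of
smoothness tends to $\eta_0>0$.

Let $Z\in\mathcal P^\Sigma$ be nonconstant and let $j\geq1$. Since $Z(0)$ is a unit,
\[
\Lambda:=R/(Z(F),V^j)=\Z_p[F]/(Z(F),p^j).
\]
The operator $Z(F)$ is invertible on $M''$, so $M\otimes_R\Lambda=M'/(Z(F),p^j)M'$.
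By \eqref{eq:charpoly}, $\val\Res(P_{X_n}^\Sigma,Z)$ is the $\Z_p$-length of
$M'/Z(F)M'$. Thus
\[
\min\bigl\{j,\val\Res(P_{X_n}^\Sigma,Z)\bigr\}
=\min\bigl\{j,\log_p\#(M\otimes_R\Lambda)\bigr\}.
\]
The same identity relates $\val\det Z(B_n)$ to the $\Lambda$-module
$\Z_p^n/(Z(B_n),p^j)\Z_p^n$, on which $F$ acts as $B_n$. A $\Z_p$-linear surjection
from $\Z_p^n$ onto a finite $\Lambda$-module $G$ intertwines $B_n$ and $F$ with
probability $|G|^{-n}$. So the moments of this module tend to $1$, and it converges
to $\mu_\Lambda$ by Proposition \ref{prop:moments}.

By Theorem \ref{thm:cartier}, the two truncated valuations have the same limiting
distribution for every $j$. Theorem \ref{thm:shen} now applies to
$Q_n=P_{X_n}^\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
Let $\cO$ be a complete discrete valuation ring with residue field $\F_p$. The
cokernel of a large Haar matrix over $\cO$ has the limiting law
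$G\mapsto\eta_0/\#\Aut G$ \cite{FW}; the proof is the same for $\Z_p$ and for
$\F_p[[T]]$. Under this law, length $c$ has probability $p^{-c}\eta_c$ and rank $c$
has probability $p^{-c^2}\eta_c^2/\eta_0$ \cite{CL}. For
$\Lambda=\cO/\mathfrak m^j$, the law $\mu_\Lambda$ is its reduction. If $j>c$, a
finitely generated $\cO$-module has length $c$ exactly when its reduction modulo
$\mathfrak m^j$ does, and it then equals that reduction.

For (1), apply Theorem \ref{thm:cartier} with $\Lambda=R/(F,V)=\F_p$.

For (2), use $\Lambda=\F_p[F]/(F^j)$. By \eqref{eq:charpoly}, the number of unit
roots is $N$ minus the dimension of the $F$-nilpotent part of $M/VM$.

For (3), use $\Lambda=\F_p[V]/(V^j)$. The height of $\Phi_{X_n}$ is $\dim M/pM$.
Since $V$ is injective and $p=VF$,
\begin{equation}\label{eq:height}
\dim M/pM=N+\dim M/FM .
\end{equation}

For (4), use $\Lambda=R/(F-1,V^j)=\Z/p^j\Z$.
\end{proof}

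\begin{proof}[Proof of Theorem \ref{thm:CY}]
Here $J=J_0=\{\one\}$ and $N=1$. Let $G$ be a finite $R$-module such that $G/VG$ is
one-dimensional, spanned by the image of $g\in G$. By Corollary \ref{cor:model},
the scalar $A$ is asymptotically uniform. So Proposition \ref{prop:lift} gives
\[
\Prob(g\text{ extends})\longrightarrow|G|^{-1}.
\]
By Proposition \ref{prop:smooth}, the same limit holds conditional on smoothness.

First take $G=\F_p[V]/(V^h)$, with $F=0$ and $g=1$. Then $g$ extends exactly when
the cyclic $\F_p[[V]]$-module $M/FM$ has length at least $h$. By
\eqref{eq:height}, the height exceeds $h$ with limiting probability $p^{-h}$. This
proves the first assertion.

Next take $G=\Z/p^j\Z$ and $g=1$, where $F$ acts as a unit $\lambda$ and $V$ acts as
$p\lambda^{-1}$. Then $g$ extends exactly when the height is $1$ and the unit root
is congruent to $\lambda$ modulo $p^j$. This has limiting probability $p^{-j}$ for
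every $\lambda$, which proves the second assertion.
\end{proof}

\end{document}
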